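\documentclass[11pt]{article}
\usepackage{fullpage,mathpazo,parskip,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{openquestion}[theorem]{Open Question}
\numberwithin{equation}{section}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\T}{\mathsf T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\sdp}{\mathsf{sdp}}
\newcommand{\sos}{\mathsf{sos}}
\newcommand{\ld}{\mathsf{ld}}
\newcommand{\He}{\mathsf{He}}
\DeclareMathOperator{\tr}{tr}

\title{An Optimal Semidefinite Hierarchy for Gaussian Processes,\\ and Polynomials That Beat It}
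\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the best upper bound that a semidefinite relaxation can certify on the supremum of an arbitrary Gaussian process. A single hierarchy attains it, with sum-of-squares (SoS) proofs written in the \emph{disorder}. For a process with $N$ Gaussian coefficients, level $O(\eps^{-3/2}\log^{5/2}(2rN/\eps))$ is within a factor $1+\eps$ of every relaxation of size $r$.

We then show that low-degree polynomials can be much stronger. For every $k$ there is a Gaussian process on which a polynomial of constant degree certifies the bound $2+o(1)$, while every semidefinite relaxation of size $\exp(N^{c})$, however it is tailored to the process, has value at least $k-o(1)$. So these two standard models of average-case certification are not equivalent up to any constant factor.
\end{abstract}

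\tableofcontents

\section{Introduction}

Maximizing a Gaussian process with $N$ independent coefficients means maximizing $\ip{G,x}$ over a compact set $K\subset\R^N$, where $G\sim\mathcal N(0,I_N)$. For a mixed spherical spin glass, $K$ consists of the vectors $(\gamma_p\sqrt n\,\sigma^{\ot p})_p$ with $|\sigma|=1$. Other covariances and other domains only change $K$. Sandhu and Shi \cite{SS} asked what SoS-type proofs can certify across large families of such problems, and how their power compares with that of low-degree polynomials. We take up both questions for certificates on the maximum itself:
\begin{center}
\emph{Which semidefinite program is best for a given Gaussian process,\\ and is it as good as the best low-degree polynomial?}
\end{center}

The best program comes from a hierarchy that we call the \emph{disorder hierarchy} (Theorem~\ref{thm:opt}). It can be worse than a polynomial of constant degree by an arbitrarily large factor (Theorem~\ref{thm:sep}). Three ideas lead to these results.
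\begin{itemize}
\item The indeterminates of an SoS proof can be the coefficients $G$, with one proof for each fixed $x\in K$. Such proofs require no algebraic description of $K$.
\item After a little Gaussian noise, every function with positive semidefinite (PSD) values is extremely close to a sum of squares of low-degree matrix polynomials.
\item A semidefinite certificate factors into one part that sees the solution and one part that sees the disorder. It is fooled by a planted structure that is hidden from each part separately, even if the two together would reveal it.
\end{itemize}

The disorder hierarchy relates to the familiar approaches as follows.
\begin{description}
\item[Disorder hierarchy vs.\ Lasserre hierarchy.] The Lasserre hierarchy fixes $G$ and relaxes the distribution of $x$. Here $x$ is a true point of $K$, and the conditional distribution of $G$ is relaxed.
\item[Disorder hierarchy vs.\ HES hierarchy.] The hierarchy of \cite{SS} bounds the energy of high-entropy step (HES) distributions, and so gives no bound on the maximum. Ours bounds the maximum for every $G$.
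\item[Disorder hierarchy vs.\ low-degree polynomials.] Both look for a polynomial that dominates $\ip{G,x}$ for each $x\in K$. The hierarchy also asks for an SoS proof of each of these inequalities.
\end{description}

The paper is organized as follows.
\begin{enumerate}
\item Sections~\ref{sec:contrib}--\ref{sec:related} give the results, their implications and earlier work. Section~\ref{sec:overview} outlines the proofs, and Section~\ref{sec:prelim} collects the tools we cite.
\item Section~\ref{sec:smooth} approximates PSD-valued functions by sums of squares, and Section~\ref{sec:opt} deduces that the hierarchy is optimal.
\item Section~\ref{sec:sep} proves the separation. Section~\ref{sec:disc} lists open problems.
\end{enumerate}

\subsection{Contributions}\label{sec:contrib}

Write $h_K(G)=\sup_{x\in K}\ip{G,x}$. A \emph{semidefinite relaxation of size $r$} of $K$ is a set
\[
\widetilde K=\{\pi(Z): Z\in\mathcal L,\ Z\succeq0\}\supseteq K,
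\]
where $\mathcal L$ is an affine space of symmetric $r\times r$ matrices and $\pi$ is an affine map. Both may depend on $K$ in any way, but not on $G$. Each level of the Lasserre hierarchy for a spin glass is an example, also after valid constraints are added.

\begin{definition}[Three kinds of certificate]
For a nonempty compact $K\subset\R^N$ and integers $r,d\ge1$, let
\begin{align*}
\sdp_r(K)&=\inf\{\E\,h_{\widetilde K}(G):\ \widetilde K\text{ is a semidefinite relaxation of $K$ of size at most }r\},\\
\ld_d(K)&=\inf\{\E\,U(G):\ \deg U\le2d,\ \ U-\ip{\cdot,x}\ge0\text{ on $\R^N$ for all }x\in K\},\\
\sos_d(K)&=\inf\{\E\,U(G):\ \deg U\le2d,\ \ U-\ip{\cdot,x}\text{ is a sum of squares for all }x\in K\}.
\end{align*}
We call $\sos_d$ level $d$ of the \emph{disorder hierarchy}.
\end{definition}

Clearly $\E\,h_K\le\ld_d(K)\le\sos_d(K)$.

\begin{theorem}[Optimality of the disorder hierarchy]\label{thm:opt}
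There is an absolute constant $C$ with the following property. For every nonempty compact $K\subset\R^N$, every $r\ge1$, every $\eps\in(0,1]$ and every $d\ge C\eps^{-3/2}\log^{5/2}(2rN/\eps)$,
\[
\sdp_{\binom{N+d}{d}}(K)\ \le\ \sos_d(K)\ \le\ (1+\eps)\,\sdp_r(K).
\]
\end{theorem}

So polylogarithmic levels of the hierarchy certify the same bounds, up to $1+\eps$, as all relaxations of quasi-polynomial size. No symmetry, isotropy or polynomial structure is assumed.

\paragraph{Pseudo-couplings}
The mean of $h_K$ is the largest value of $\E\ip{G,x}$ over couplings of $G$ with a random $x\in K$. The hierarchy has a formula of the same shape.

\begin{proposition}[Dual formula]\label{prop:dual}
The value $\sos_d(K)$ is the supremum of $\sum_x\pE_x\ip{G,x}$ over all \emph{pseudo-couplings}. These are finite families $(\pE_x)$, indexed by points of $K$, of linear functionals on polynomials in $G$ of degree at most $2d$, such that each $\pE_x$ is nonnegative on squares and $\sum_x\pE_x=\E$.
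\end{proposition}

\paragraph{A separation}
It is natural to expect that $\ld$ and $\sos$ agree up to a constant factor, once the degree is allowed to grow. They do not.

\begin{theorem}[Polynomials beat all small semidefinite programs]\label{thm:sep}
For every integer $k\ge2$ there are constants $d_0$ and $c>0$, and random compact sets $K\subset\R^N$ along a sequence $N\to\infty$, such that with probability $1-o(1)$,
\[
\ld_{d_0}(K)\le2+o(1)\qquad\text{and}\qquad\sdp_r(K)\ge k-o(1)\quad\text{for all }r\le\exp(N^c).
\]
\end{theorem}

The set $K$ is drawn once and then fixed. The polynomial and the relaxation may both depend on it. For the sets we construct, $k+o(1)$ is the bound given by Cauchy--Schwarz, so no relaxation of this size improves on the trivial one.

\paragraph{Smoothing produces sums of squares}
Both theorems use the next one. Here $\T_\rho$ is the Gaussian noise operator and $\|Z\|_2^2=\E\|Z(G)\|_F^2$. The degree does not depend on the number of variables.

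\begin{theorem}[Smoothed PSD-valued functions]\label{thm:smooth}
There is an absolute constant $C$ with the following property. Let $Z$ be a function on $\R^N$ whose values are PSD $r\times r$ matrices, with $\|Z\|_2<\infty$. Let $\eps,\eta\in(0,1/2]$ and $d\ge C\eps^{-3/2}\log^{5/2}(r/\eta)$. Then there are finitely many polynomials $P_i$ of degree at most $d$, with values in the symmetric matrices, such that
\[
\Big\|\T_{1-\eps}Z-\sum_iP_i^2\Big\|_2\le\eta\,\|Z\|_2 .
\]
\end{theorem}

\subsection{Implications for Sum-of-Squares relaxations}

\paragraph{A complete method for lower bounds}
By Theorem~\ref{thm:opt} and Proposition~\ref{prop:dual}, a pseudo-coupling of large value defeats every small relaxation. Conversely, if every relaxation of size $\binom{N+d}{d}$ has large value, then so does some pseudo-coupling of level $d$.

\paragraph{Quiet planting is not complete}
SoS lower bounds are usually derived from a distribution of instances that contain good solutions and have the same low-degree moments as $G$. Such a distribution is a special pseudo-coupling. In Theorem~\ref{thm:sep}, every distribution that matches $2d_0$ Gaussian moments has $\E\,h_K\le2+o(1)$. The lower bound of $k$ there cannot come from any of them.

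\paragraph{Optimality of SoS on average}
One aim of \cite{SS}, following Barak \cite{Bar}, is to understand whether SoS is optimal for average-case problems. For certifying Gaussian processes, a suitable SoS hierarchy is optimal among semidefinite relaxations. It is not optimal among certificates that can be evaluated in polynomial time.

\paragraph{Scope}
All three kinds of certificate are non-uniform: we bound the cost of using them, and not the cost of finding them from $K$. The results concern certification. They do not settle the conjectures of \cite{SS} on search and rounding.

\subsection{Related work}\label{sec:related}

\paragraph{Arbitrary semidefinite relaxations}
The closest result is that of Lee, Raghavendra and Steurer \cite{LRS}. They show that the Lasserre hierarchy is optimal among polynomial-size relaxations for worst-case constraint satisfaction. The idea of replacing one factor of a PSD factorization by the square of a low-degree matrix polynomial is theirs. Exponential lower bounds have recently been proved for constraint satisfaction \cite{KL} and for the matching polytope \cite{OAI}. We know of no earlier optimal hierarchy for a fixed Gaussian input distribution and an arbitrary feasible set. Our factorization step adapts \cite{GPT,BDP}.

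\paragraph{SoS and low-degree polynomials}
Pseudo-calibration \cite{BHK} builds SoS lower bounds from planted distributions. It has been carried out for the Sherrington--Kirkpatrick model \cite{GJJ} and for random tensors \cite{PR}. Hopkins et al.\ \cite{HKP} reduce robust SoS distinguishers to spectral ones, and Hsieh et al.\ \cite{HKK} derive other rigorous consequences of low-degree bounds. Quiet planting for certification appears in \cite{BKW}, and \cite{KVWX} shows that it is complete for low-degree refutation. Known algorithms that beat these models on average, such as those in \cite{HW,KLM}, exploit codes or linear algebra over finite fields. We are not aware of an earlier Gaussian process that separates low-degree polynomials from all small relaxations.

\paragraph{Related hierarchies and tools}
Polynomial bounds on a value function, optimized against a fixed marginal, appear in Lasserre's work on parametric optimization \cite{Las}. There the solution and the parameter are relaxed together. Our Lemma~\ref{lem:jackson} is a dual form of the heat-smoothing argument of Mendel and Naor \cite{MN} and of Eskenazis and Ivanisvili \cite{EI}.

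\section{Technical Overview}\label{sec:overview}

\subsection{From a relaxation to one polynomial}
A relaxation with value $h(G)$ gives an identity $h(G)-\ip{G,x}=\ip{Q(G),Z(x)}$ in which $Q$ and $Z$ are PSD. Noise applied to $G$ shrinks $\ip{G,x}$ by a factor $1-\eps$ and makes $Q$ a sum of squares, up to a small error. That error does not depend on $x$, so a single polynomial of small mean absorbs it.

\subsection{Technical challenges}
\begin{description}
\item[Square roots lose smoothness.] The matrix $\T_\sigma Z$ is smooth, but its square root need not be. We take the root first and split off $(\T_\sigma\sqrt Z)^2$. The remainder is PSD and has at most half the squared norm of $Z$, however little noise is used. We can therefore repeat the step many times within a fixed budget of noise.
\item[Hermite truncation is too weak.] It controls the squares only in $L^1$. We need $L^2$, so we approximate the roots in $L^4$ using complex noise.
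\end{description}

\subsection{Structure of the separation}
A point of $K$ has $k$ layers $y_1,\dots,y_k$, and each can contribute about $1$ by aligning with its own block of $G$. Random maps, which we call the \emph{design}, compute later layers from earlier ones. A \emph{relay} of degree five turns $y_i$ into a vector $c_{ij}$. A \emph{mixer} of high degree turns $(c_{ij})_{i<j}$ into $y_j$.

Suppose $y_i$ is aligned with its block. A typical relay preserves correlation, so applying it to that block predicts $c_{ij}$. The mixer has just enough outputs that one predicted input lets a spectral bound rule out any alignment of $y_j$. Hence at most one layer is aligned, and a polynomial certifies this.

The statement that a relay preserves correlation involves both the solution and the disorder. We plant a violation of it into the design. The violation is invisible to low-degree polynomials in the design if only the solution is known, and also if only the disorder is known. A second use of Theorem~\ref{thm:smooth}, now with the design as the variable, shows that the disorder hierarchy cannot exclude it.

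\section{Preliminaries}\label{sec:prelim}

We write $|\cdot|$ for the Euclidean or Frobenius norm, and $\|f\|_q=(\E|f|^q)^{1/q}$ under the standard Gaussian measure. The noise operator is $\T_\rho f(G)=\E_\xi f(\rho G+\sqrt{1-\rho^2}\,\xi)$. It multiplies the Hermite component of degree $t$ by $\rho^t$, which also defines it on polynomials for complex $\rho$. The orthogonal projection onto degree at most $D$ is $\Pi_D$.

\begin{fact}[Hypercontractivity {\cite{Jan}}]\label{fact:hyper}
If $f$ is a real polynomial of degree at most $D$, with $D\ge1$, and $q\ge2$, then $\|f\|_q\le(q-1)^{D/2}\|f\|_2$. By H\"older's inequality it follows that $\|f\|_2\le3^D\|f\|_1$ and $\|f\|_{1+1/D}\le9\|f\|_1$.
\end{fact}

\begin{fact}[Complex noise {\cite{Wei,Epp}}]\label{fact:complex}
If $z\in\mathbb C$ and $|1-z^2|\le2(1-|z|^2)$, then $\|\T_zf\|_4\le\|f\|_4$ for every complex polynomial $f$ on $\R^N$.
\end{fact}

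The same holds for vector-valued $f$, by averaging over complex Gaussian linear functionals of $f$.

\begin{fact}[Matrix deviation {\cite{LMPV}}]\label{fact:dev}
Let $A$ have $m$ rows of independent standard Gaussians, and let $\mathcal U$ lie in the ball of radius $2$. With probability at least $1-2e^{-t^2}$,
\[
\sup_{u\in\mathcal U}\big||Au|-\sqrt m\,|u|\big|\le C\Big(\E\sup_{u\in\mathcal U}|\ip{G,u}|+t\Big).
\]
\end{fact}

We apply this to tensor products of a bounded number of vectors in unit balls, and to sums of two such products. By Dudley's bound, the expected supremum is then at most a constant times the square root of the total dimension of the factors.

The overlap $R$ of two independent uniform unit vectors in $\R^m$ has the law of $G_1/|G|$, which is independent of $|G|$. Hence
\begin{equation}\label{eq:overlap}
\E|R|^s=\E|G_1|^s\big/\,\E|G|^s\le(s/m)^{s/2}\qquad(s\ge2).
\end{equation}

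\begin{lemma}[Continuity]\label{lem:net}
Suppose every point of $K$ is within distance $\delta$ of $K'$, and $U$ is feasible for $\sos_d(K')$. Then $U+\frac\delta2(\sqrt N+|G|^2/\sqrt N)$ is feasible for $\sos_d(K)$. In particular $\sos_d(K)\le\sos_d(K')+\delta\sqrt N$.
\end{lemma}
\begin{proof}
If $|e|\le\delta$, the added term minus $\ip{G,e}$ is a nonnegative quadratic, and so a sum of squares.
\end{proof}

\section{Sum-of-Squares Approximation of PSD-Valued Functions}\label{sec:smooth}

\subsection{Splitting off one square}

\begin{lemma}\label{lem:peel}
Let $Z$ be PSD-valued with $\|Z\|_2<\infty$, and let $\sigma\in(0,1)$. Then $Z'=\T_\sigma Z-(\T_\sigma\sqrt Z)^2$ is PSD-valued, and $\|Z'\|_2^2\le\frac12\|Z\|_2^2$.
\end{lemma}
\begin{proof}
For PSD matrices $S$ and $B$ we have
\begin{equation}\label{eq:roots}
|(S-B)B|\le|S^2-B^2|.
\end{equation}
To see this, take orthonormal eigenvectors $u_i$ of $S$ and $v_j$ of $B$, with eigenvalues $s_i$ and $b_j$. In these bases the two matrices have entries $(s_i-b_j)b_j\ip{u_i,v_j}$ and $(s_i-b_j)(s_i+b_j)\ip{u_i,v_j}$.

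Fix $G$. Let $S=Z(\sigma G+\sqrt{1-\sigma^2}\,\xi)^{1/2}$, $M=\E_\xi S^2$ and $B=\sqrt M$. Then $Z'(G)=\E_\xi(S-\E_\xi S)^2$. Therefore
\[
0\preceq Z'(G)\preceq M\qquad\text{and}\qquad Z'(G)\preceq\E_\xi(S-B)^2 .
\]
The first relation gives $|Z'(G)|^2\le\ip{Z'(G),M}\le|M|^2$. The second, with \eqref{eq:roots}, gives
\[
|Z'(G)|^2\le\ip{Z'(G),M}\le\E_\xi|(S-B)B|^2\le\E_\xi|S^2-M|^2=\E_\xi|S^2|^2-|M|^2 .
\]
Adding the two bounds yields $2|Z'(G)|^2\le\E_\xi|S^2|^2$. Now average over $G$.
\end{proof}

\subsection{Polynomial approximation in \texorpdfstring{$L^4$}{L4}}

\begin{lemma}\label{lem:jackson}
Let $f\in L^4$ take values in a finite-dimensional Euclidean space, and let $\delta\in(0,1)$. For each $d$ there is a polynomial $P$ of degree at most $d$, with values in the same space, such that
\[
\|\T_{1-\delta}f-P\|_4\le\exp\big(-d(\delta/2)^{3/2}\big)\,\|f\|_4 .
\]
\end{lemma}
\begin{proof}
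The distance to a finite-dimensional subspace is attained and is continuous, so we may assume that $f$ is a polynomial. By duality, the distance in question equals $\E\ip{\T_{1-\delta}f,g}$ for some $g$ with $\|g\|_{4/3}\le1$ that annihilates all polynomials of degree at most $d$. Then $F(z)=\E\ip{\T_zf,g}$ is a polynomial in $z$ divisible by $z^{d+1}$.

Put $\zeta=(1+z)/(1-z)$. The condition in Fact~\ref{fact:complex} reads $|\zeta|\le2\operatorname{Re}\zeta$. So $|F|\le\|f\|_4$ on the lens $\{z:|\arg\zeta|<\pi/3\}$. The function $\varphi(z)=(\zeta^{3/2}-1)/(\zeta^{3/2}+1)$ maps this lens conformally onto the unit disc, with $\varphi(0)=0$. Schwarz's lemma gives $|F(z)|\le|\varphi(z)|^d\|f\|_4$. At $z=1-\delta$ we have $1\le\zeta\le2/\delta$, and so $0\le\varphi(z)\le1-\zeta^{-3/2}\le\exp(-(\delta/2)^{3/2})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:smooth}}

Let $s=\lceil2\log_2(2/\eta)\rceil$ and $\sigma=(1-\eps)^{1/s}$, so that $1-\sigma\ge\eps/s$. Starting from $Z_0=Z$, define $Y_j=\T_\sigma\sqrt{Z_j}$ and $Z_{j+1}=\T_\sigma Z_j-Y_j^2$. By Lemma~\ref{lem:peel}, each $Z_j$ is PSD-valued and $\|Z_j\|_2\le2^{-j/2}\|Z\|_2$. Unrolling the recursion,
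\[
\T_{1-\eps}Z=\sum_{j<s}\T_\sigma^{\,s-1-j}(Y_j^2)+Z_s .
\]
Let $\theta=\exp(-d(\eps/2s)^{3/2})$. Lemma~\ref{lem:jackson} gives symmetric matrix polynomials $P_j$ of degree at most $d$ with $\|Y_j-P_j\|_4\le\theta\|\sqrt{Z_j}\|_4$. We also have $\|Y_j\|_4\le\|\sqrt{Z_j}\|_4$ and $\|\sqrt{Z_j}\|_4^2=\|\tr Z_j\|_2\le\sqrt r\,\|Z_j\|_2$. Hence
\[
\|Y_j^2-P_j^2\|_2\le\|Y_j-P_j\|_4\big(\|Y_j\|_4+\|P_j\|_4\big)\le3\theta\sqrt r\,2^{-j/2}\|Z\|_2 .
\]
So $\sum_j\T_\sigma^{\,s-1-j}(P_j^2)$ is within $(2^{-s/2}+11\theta\sqrt r)\|Z\|_2$ of $\T_{1-\eps}Z$. This is at most $\eta\|Z\|_2$ when $C$ is large.

Finally, each $\T_\rho(P^2)$ is a sum of squares of the same degree. Indeed, expand $P(\rho G+\sqrt{1-\rho^2}\,\xi)=\sum_\alpha P_\alpha(G)H_\alpha(\xi)$ in orthonormal Hermite polynomials of $\xi$. Then $\T_\rho(P^2)=\sum_\alpha P_\alpha^2$. \qed

\section{Optimality of the Disorder Hierarchy}\label{sec:opt}

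\subsection{A bounded factorization}

\begin{lemma}\label{lem:factor}
Let $K'$ be a finite subset of the unit ball, contained in a relaxation $\widetilde K$ of size $r$. Put $h(G)=\sup\{\ip{G,x}:x\in\widetilde K,\ |x|\le1\}$ and $r'=r+N+1$. There are PSD matrices $Z(x)$ and $Q(G)$ of size at most $r'$, with $Q$ measurable, such that for all $x\in K'$ and $G\in\R^N$,
\[
h(G)-\ip{G,x}=\ip{Q(G),Z(x)},\qquad\tr Z(x)\le r',\qquad\tr Q(G)\le2|G| .
\]
\end{lemma}
\begin{proof}
For $x\in K'$ choose a PSD matrix $Z_0(x)\in\mathcal L$ with $\pi(Z_0(x))=x$, and set
\[
Z_1(x)=Z_0(x)\oplus\begin{pmatrix}1&x^\top\\x&I\end{pmatrix}.
\]
Let $\omega$ be a signed measure on $K'$ with $\int Z_1\,d\omega\succeq0$. Write $a$ for its mass and $b=\int x\,d\omega$. The second block shows that $|b|\le a$. If $a>0$, the first block shows that $b/a\in\widetilde K$. In all cases,
\begin{equation}\label{eq:positive}
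\int\big(h(G)-\ip{G,x}\big)\,d\omega(x)\ge0 .
\end{equation}

Restrict the matrices $Z_1(x)$ to the sum of their ranges. Choose a probability measure $\nu$ on $K'$ that maximizes the determinant of $M=\int Z_1\,d\nu$, and let $Z(x)=M^{-1/2}Z_1(x)M^{-1/2}$. Then $\int Z\,d\nu=I$. First-order optimality in the direction of the point mass at $x$ gives $\tr Z(x)\le r'$.

By \eqref{eq:positive}, the map that sends $\int Z\,d\omega$ to $\int(h(G)-\ip{G,x})\,d\omega$ is well defined, linear, and nonnegative on PSD matrices. Its domain contains $I$. By the M.~Riesz extension theorem it has the form $\ip{Q,\cdot}$ with $Q\succeq0$. Taking $\omega=\nu$ gives $\tr Q\le2|G|$. The choice of $Q$ with least norm is measurable in $G$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:opt}}

Let $U$ be feasible for $\sos_d(K)$. The set of all $x$ for which $U-\ip{\cdot,x}$ is a sum of squares contains $K$. It is a semidefinite relaxation whose variable is a Gram matrix of size $\binom{N+d}d$, and its value at $G$ is at most $U(G)$. This proves the first inequality.

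For the second, both sides are translation invariant and homogeneous, and both vanish if $K$ is a point. So assume that $0\in K$ and $\max_K|x|=1$. Fix a relaxation $\widetilde K$ of size at most $r$, and let $w=\E\,h_{\widetilde K}$. Then $w\ge(2\pi)^{-1/2}\ge1/3$. By Lemma~\ref{lem:net}, it suffices to show that $\sos_d(K')\le(1+\eps)w$ for each finite $K'\subseteq K$.

Take $h,Q,Z$ from Lemma~\ref{lem:factor}, so that $\|Q\|_2\le2\sqrt N$. Put $\rho=1-\eps/4$ and $\beta=\eps/(12r')$. Theorem~\ref{thm:smooth} with $\eta=\beta/(2\sqrt N)$ gives polynomials $P_i$ of degree at most $d'=O(\eps^{-3/2}\log^{5/2}(2rN/\eps))$ such that
\[
E:=\Pi_{2d'}\T_\rho Q-\sum_iP_i^2\qquad\text{satisfies}\qquad\|E\|_2\le\beta .
\]
Applying $\Pi_{2d'}\T_\rho$ to the factorization gives the polynomial identity
\[
\Pi_{2d'}\T_\rho h-\rho\ip{G,x}=\sum_i|Z(x)^{1/2}P_i|^2+\ip{E,Z(x)} .
\]
Define
\[
U=\frac1\rho\Big(\Pi_{2d'}\T_\rho h+\frac{r'\beta}2+\frac{r'}{2\beta}|E|^2\Big).
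\]
Then for every $x\in K'$,
\[
\rho\big(U-\ip{G,x}\big)=\sum_i|Z(x)^{1/2}P_i|^2+\frac{r'}{2\beta}\Big|E+\frac\beta{r'}Z(x)\Big|^2+\frac\beta{2r'}\big(r'^2-|Z(x)|^2\big).
\]
The last term is a nonnegative constant, so $U$ is feasible at level $2d'$. Its mean is at most $(w+r'\beta)/\rho\le(1+\eps/4)w/\rho\le(1+\eps)w$. \qed

\subsection{Proof of Proposition~\ref{prop:dual}}

For finite $K$, maximizing over pseudo-couplings is a semidefinite program. Its dual is the program defining $\sos_d(K)$, with $U$ as the multiplier of the constraint $\sum_x\pE_x=\E$. The choice $\pE_x=\E/|K|$ is strictly feasible, so the two values agree. For compact $K$, Lemma~\ref{lem:net} shows that $\sos_d(K)$ is the supremum of $\sos_d(K')$ over finite subsets $K'$. \qed

\section{Low-Degree Polynomials vs.\ Semidefinite Relaxations}\label{sec:sep}

Fix $k\ge2$, and an even integer $p\ge4$ such that
\begin{equation}\label{eq:p}
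2(p+1)\big(1-k^{-10}/2\big)^{(p-1)/2}\le\frac1{2k}.
\end{equation}
In this section $n\to\infty$, and constants may depend on $k$ and $p$.

\subsection{The process}

Define dimensions recursively by
\[
n_1=n,\qquad m_i=n_i\lceil\log n\rceil,\qquad n_j=\Big\lceil n^{-1/2}\prod_{i<j}m_i^{p/2}\Big\rceil\quad(2\le j\le k),
\]
and let $N=\sum_jn_j=n^{O(1)}$. The \emph{design} $W$ consists of matrices with independent standard Gaussian entries:
\begin{itemize}
\item a \emph{relay} $A_{ij}$ with $m_i$ rows and $n_i^5$ columns, for $1\le i<j\le k$;
\item a \emph{mixer} $B_j$ with $n_j$ rows and $\prod_{i<j}m_i^p$ columns, for $2\le j\le k$.
\end{itemize}
For $y\in\R^n$, put $y_1=y$ and
\[
c_{ij}=m_i^{-1/2}A_{ij}\,y_i^{\ot5},\qquad y_j=n_j^{-1/2}B_j\bigotimes_{i<j}c_{ij}^{\ot p},\qquad x_W(y)=\big(y_j/\sqrt{n_j}\big)_{j\le k}.
\]
Our set is $K_W=\{x_W(y):|y|=1\text{ or }y=0\}$. Write $G=(G_1,\dots,G_k)$ and $g_j=G_j/\sqrt{n_j}$. The process is then
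\[
\ip{G,x_W(y)}=\sum_{j\le k}\ip{g_j,y_j}.
\]

We have $m_i/n_i\to\infty$ and $n_j/\sum_{i<j}m_i\to\infty$. By Fact~\ref{fact:dev} and polarization, the following hold with probability $1-o(1)$.
\begin{description}
\item[(W1)] $m_i^{-1}\ip{A_{ij}u^{\ot5},A_{ij}u'^{\ot5}}=\ip{u,u'}^5+o(1)$, uniformly over $|u|,|u'|\le2$.
\item[(W2)] $n_j^{-1/2}|B_ju|\le1+o(1)$, uniformly over tensor products $u$ of unit vectors.
\end{description}
On this event, all $y_j$ and $c_{ij}$ have norm at most $1+o(1)$.

Let $\Lambda(W)=\sum_j\sup_{|y|=1}|y_j|$. If $|y_j|\le a$, then $\frac a2(1+|g_j|^2)-\ip{g_j,y_j}$ is a sum of squares with mean $a$. So $\sos_1(K_W)\le\Lambda(W)$. By the tail bound in Fact~\ref{fact:dev}, the normalized norm of each relay and mixer on product tensors tends to $1$ in every $L^s$. The quantity $\Lambda$ is at most a fixed polynomial in these norms, which equals $k$ when they all equal $1$. Thus
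\begin{equation}\label{eq:trivial}
\sos_1(K_W)\le\Lambda(W),\qquad\E\,(\Lambda-k)_+^2=o(1).
\end{equation}

\subsection{The polynomial certificate}

\begin{proposition}\label{prop:cert}
There is a constant $d_0$ such that $\ld_{d_0}(K_W)\le2+o(1)$ with probability $1-o(1)$.
\end{proposition}
\begin{proof}
Let $c'_{ij}=m_i^{-1/2}A_{ij}\,g_i^{\ot5}$. View $n_j^{-1/2}B_j^\top g_j$ as a tensor with $p$ slots for each layer before $j$. Fix $i<j$ and a pair $\kappa$ of slots of layer $i$, and contract both slots with $c'_{ij}$. Flatten the result into a square matrix $M_{ij\kappa}$, placing half of the remaining slots of each layer on each side. Its side length is
\[
m_i^{-1}\prod_{l<j}m_l^{p/2}\le n_j/\sqrt n .
\]
Given $G$ and the relays, its entries are independent centered Gaussians of variance $|g_j|^2|c'_{ij}|^4/n_j$. Hence $\E_{W,G}\tr(M_{ij\kappa}M_{ij\kappa}^\top)^s\le C_sNn^{-s/2}$, which is $o(1)$ for a large constant $s$. Define
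\[
\Psi(G)=\sum_j\big(|g_j|^2-1\big)^2+\sum_{i,j,\kappa}\tr(M_{ij\kappa}M_{ij\kappa}^\top)^s .
\]
This is a nonnegative polynomial in $G$ of constant degree. By Markov's inequality, $\E_G\Psi=o(1)$ with probability $1-o(1)$. Fix such a design that also satisfies (W1) and (W2).

\paragraph{At most one layer is aligned}
Suppose $\Psi(G)\le\delta$. Write $o_\delta(1)$ for quantities that vanish as $n\to\infty$ and then $\delta\to0$. All $g_i$ and $c'_{ij}$ have norm $1+o_\delta(1)$, and every $M_{ij\kappa}$ has operator norm $o_\delta(1)$.

Assume that $\ip{g_i,y_i}>1/k$, and let $j>i$. By (W1), $\ip{c_{ij},c'_{ij}}\ge k^{-5}-o(1)$. Write $c_{ij}=\alpha c'_{ij}+e$ with $e\perp c'_{ij}$. For small $\delta$ and large $n$, we have $|\alpha|\le2$ and $|e|^2\le1-k^{-10}/2$.

Expand $c_{ij}^{\ot p}$ inside $\ip{g_j,y_j}$ into $2^p$ terms. A term with at least two factors $\alpha c'_{ij}$ is $\alpha^2$ times a bilinear form of some $M_{ij\kappa}$, evaluated on vectors of bounded norm. It is therefore $o_\delta(1)$. Each of the other $p+1$ terms is at most $2|e|^{p-1}$, by (W2) and Cauchy--Schwarz. By \eqref{eq:p},
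\[
\ip{g_j,y_j}\le\frac1{2k}+o_\delta(1)\le\frac1k .
\]
So at most one layer contributes more than $1/k$, and the total is at most $2-1/k+o_\delta(1)$. Fix $\delta$ small enough that this is at most $2$ for all large $n$.

\paragraph{A bound valid everywhere}
For every $G$ we have $h_{K_W}(G)\le2\sum_j|g_j|\le3k+\Psi(G)$. Considering the cases $\Psi\le\delta$ and $\Psi>\delta$ separately, we see that $U=2+(1+3k/\delta)\Psi$ dominates $h_{K_W}$ on all of $\R^N$. Its mean is $2+o(1)$.
\end{proof}

\subsection{Quiet Gaussian mixtures}

Let $c_0=1/(24kp)$ and $D_0=\lfloor n^{c_0}\rfloor$. Call a random vector $X$ \emph{quiet} if every nonnegative polynomial $f$ of degree at most $D_0$ satisfies $\E f(X)\le(1+n^{-1/25})\E f(\xi)$, where $\xi$ is standard Gaussian. For a diagonal matrix $\Gamma$, let $\Gamma_+$ be its entrywise absolute value.

\begin{lemma}\label{lem:quiet}
Let $w$ be random, and let $J(w)$ be a matrix with orthonormal columns. Given $w$, let $X$ be a possibly degenerate Gaussian vector with mean $J(w)\mu$ and covariance $I+J(w)\Delta J(w)^\top$, where $\mu$ and $\Delta$ are fixed. For independent copies $w,\tilde w$, suppose that $\Gamma=J(w)^\top J(\tilde w)$ is diagonal and that
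\[
\sigma^2:=|\Gamma_+^{1/2}\mu|^2+|\Gamma_+^{1/2}\Delta\Gamma_+^{1/2}|^2\qquad\text{satisfies}\qquad\E\,\sigma^{2s}\le(s^{kp}n^{-1/3})^s
\]
for all integers $s\ge1$. Then $X$ is quiet, for all $n$ above an absolute constant.
\end{lemma}
\begin{proof}
Define the Hermite tensors by $e^{\ip{u,X}-|u|^2/2}=\sum_t\ip{\He_t(X),u^{\ot t}}/t!$, and let
\[
\ell_t(\xi)=\ip{\E\,\He_t(X),\He_t(\xi)}/t! .
\]
Then $\ell_0=1$, $\|\ell_t\|_2^2=|\E\,\He_t(X)|^2/t!$, and $\E f(X)=\sum_{t\le D_0}\E[f(\xi)\ell_t(\xi)]$ whenever $\deg f\le D_0$.

Given $w$, the generating function has mean $\exp(\ip{J\mu,u}+u^\top J\Delta J^\top u/2)$. So $\E[\He_t(X)\mid w]=J^{\ot t}\Theta_t$, where $\Theta_t$ is a sum over the partitions of $t$ slots into singletons and pairs. Each singleton carries $\mu$ and each pair carries $\Delta$. There are at most $t!$ partitions, and each has between $t/2$ and $t$ blocks. For $1\le t\le D_0$ it follows that
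\[
\|\ell_t\|_2^2=\frac{\E\ip{\Theta_t,\Gamma^{\ot t}\Theta_t}}{t!}\le\frac{\E|(\Gamma_+^{1/2})^{\ot t}\Theta_t|^2}{t!}\le t!\,\E(\sigma^t+\sigma^{2t})\le2t^t\big(t^{kp}n^{-1/3}\big)^{t/2}.
\]
By Fact~\ref{fact:hyper},
\[
\|\ell_t\|_{D_0+1}\le D_0^{t/2}\|\ell_t\|_2\le\sqrt2\,\big(D_0^{kp}n^{-1/12}\big)^t\le\sqrt2\,n^{-t/24}.
\]
For $f\ge0$, the same fact gives $\|f\|_{1+1/D_0}\le9\,\E f(\xi)$. H\"older's inequality now gives $\E f(X)\le(1+13\sum_{t\ge1}n^{-t/24})\E f(\xi)$.
\end{proof}

\subsection{A planting that is quiet from both sides}

\begin{proposition}\label{prop:plant}
Fix $q\in(0,1)$. There is a measure of mass at most one on triples $(W,y,G)$ with $|y|=1$, whose integral $\E_*$ satisfies $\E_*\ip{G,x_W(y)}\ge qk-o(1)$ and
\begin{align}
\E_*f(W,y)&\le(1+o(1))\,\E f(W,y),\label{eq:side-y}\\
\E_*f(W,G)&\le(1+o(1))\,\E f(W,G).\label{eq:side-G}
\end{align}
Both inequalities hold uniformly over nonnegative measurable $f$ that are polynomials of degree at most $D_0$ in $W$. On the right, $W$ and $G$ are standard Gaussian, $y$ is uniform on the sphere, and all three are independent.
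\end{proposition}

\begin{proof}
We first describe one row of a planted relay.

\paragraph{One row}
For orthonormal vectors $u,w$ and $0\le l\le5$, let $e_l(u,w)$ be the normalized sum of all five-fold tensor products with $l$ factors $w$ and $5-l$ factors $u$. These form an orthonormal basis of the space $V$ of symmetric 5-tensors over the plane spanned by $u$ and $w$. For unit vectors $w,\tilde w\perp u$,
\begin{equation}\label{eq:basis}
\ip{e_l(u,w),e_{l'}(u,\tilde w)}=\mathbf 1_{l=l'}\ip{w,\tilde w}^l .
\end{equation}
Let $u,z$ be unit vectors with $\ip{u,z}=q$. Write $z=qu+\sqrt{1-q^2}\,w$ and $u=qz+\sqrt{1-q^2}\,w'$. For $\alpha\in V$, call its coordinates $l=0,1,2$ in the basis $e_l(u,w)$ its \emph{jet at $u$}. Define its jet at $z$ in the same way, using $e_l(z,w')$.

If both jets vanish, then the binary quintic form $v\mapsto\ip{\alpha,v^{\ot5}}$ has two distinct triple roots, and so $\alpha=0$. The two jets therefore determine $\alpha$ and can be prescribed freely. Let $\mathcal N_{u,z}$ be the law of a 5-tensor whose two jets, and whose component orthogonal to $V$, are independent standard Gaussians. It has two properties.
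\begin{enumerate}
\item[(i)] In the basis $e_l(u,w)$, the component in $V$ is centered Gaussian. Its covariance depends only on $q$ and equals the identity on the block $l,l'\le2$.
\item[(ii)] The value $a=\ip{\alpha,u^{\ot5}}$ is standard Gaussian and is independent of the jet at $z$. So given $a$, in the basis $e_l(z,w')$, the mean is $a$ times a vector supported on $l\ge3$. The conditional covariance equals the identity on the block $l,l'\le2$. The vector and the covariance depend only on $q$.
\end{enumerate}

\paragraph{The planted law}
Draw $y_1=y$ uniformly. For $j=1,\dots,k$, do the following.
\begin{enumerate}
\item If $j\ge2$, draw $B_j$ with independent standard Gaussian entries, and compute $y_j$.
\item Let $u_j=y_j/|y_j|$. Draw a uniform unit vector $z_j$ subject to $\ip{z_j,u_j}=q$. Set $G_j=\chi_jz_j$, where $\chi_j$ is an independent copy of the norm of a standard Gaussian vector in $\R^{n_j}$.
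\item Draw all rows of $A_j:=(A_{jl})_{l>j}$ independently from $\mathcal N_{u_j,z_j}$, and compute the vectors $c_{jl}$.
\end{enumerate}
Let $\hat c_{ij}=c_{ij}/|c_{ij}|$, and put
\[
a_{ij}=A_{ij}u_i^{\ot5},\qquad b_j=B_j\bigotimes_{i<j}\hat c_{ij}^{\ot p}.
\]
Each of these vectors is standard Gaussian given everything drawn before it. Moreover $\hat c_{ij}=a_{ij}/|a_{ij}|$, and $u_j=b_j/|b_j|$ for $j\ge2$.

Let $\E_*$ be the expectation restricted to the event that $|a_{ij}|^2\le2m_i$ and $|b_j|^2\le2n_j$ for all $i,j$. This event has probability $1-o(1)$. Each $|y_j|$ is a product of powers of the quantities $|a_{il}|/\sqrt{m_i}$ and $|b_l|/\sqrt{n_l}$, so it tends to $1$ in probability. Since $\ip{G,x_W(y)}=q\sum_j|g_j||y_j|\ge0$, Fatou's lemma gives the lower bound $qk-o(1)$.

\paragraph{Quiet given the solution}
Condition on everything drawn before $z_j$. Then $A_j$ is a Gaussian mixture over a uniform unit vector $w\perp u_j$. We apply Lemma~\ref{lem:quiet}, where $J(w)$ consists of the basis $e_l(u_j,w)$ in each row. By \eqref{eq:basis}, the diagonal entries of $\Gamma$ are the powers $R^l$ of $R=\ip{w,\tilde w}$. By (i), $\mu=0$, and every nonzero entry of $\Delta$ has $l+l'\ge3$. Therefore $\sigma^2\le C_qm_j|R|^3$. By \eqref{eq:overlap},
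\begin{equation}\label{eq:relay}
\E\,\sigma^{2s}\le\big(C_q'\,s^{3/2}\,n^{-1/2}\log n\big)^s\le\big(s^{kp}n^{-1/3}\big)^s
\end{equation}
for large $n$. So $A_j$ is conditionally quiet. Each $B_j$ is conditionally standard Gaussian.

To prove \eqref{eq:side-y}, drop the restriction, which can only increase the left side. Then replace the matrices by independent standard Gaussians, in the reverse of the order in which they were drawn. After each replacement, integrating out the new matrix leaves a nonnegative polynomial in the earlier ones. Each step costs at most a factor $1+n^{-1/25}$.

\paragraph{Quiet given the disorder}
The pairs $(u_j,z_j)$, the norms $\chi_j$ and $|b_j|$, and the vectors $a_{ij}$ are mutually independent. In particular $G$ is standard Gaussian. Condition on $G$ and on all the norms $|a_{ij}|$ and $|b_j|$, and assume they satisfy the restriction. What remains random among these variables is a family of independent uniform directions: the vectors $\hat c_{ij}$, and the vectors $w_j'\perp z_j$ defined by $u_j=qz_j+\sqrt{1-q^2}\,w_j'$.

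Later steps of the construction use $A_j$ only through $(a_{jl})_l$, and $B_j$ only through $b_j$. So given these directions, the matrices are independent. The law of $A_j$ depends only on $w_j'$ and $(\hat c_{jl})_{l>j}$. The law of $B_j$ depends only on $(\hat c_{ij})_{i<j}$ and $w_j'$. We make two claims.
\begin{itemize}
\item \emph{Averaged over $w_j'$, with all other directions fixed, $A_j$ is quiet.} Use the basis $e_l(z_j,w_j')$ in each row. By (ii), $\sigma^2\le C_q(m_j+\sum_l|a_{jl}|^2)|R|^3$. So \eqref{eq:relay} holds again.
\item \emph{Averaged over $(\hat c_{ij})_{i<j}$, with all other directions fixed, $B_j$ is quiet.} Let $\tau=\bigotimes_{i<j}\hat c_{ij}^{\ot p}$. A row of $B_j$ has covariance $I-\tau\tau^\top$, and its mean is $\tau$ times the corresponding entry of $b_j$. Take $J$ to be $\tau$ in each row, with $\mu=b_j$ and $\Delta=-I$. Then $\sigma^2\le3n_j\prod_{i<j}|R_i|^p$, where the $R_i$ are independent overlaps in dimension $m_i$. By \eqref{eq:overlap} and the choice of $n_j$,
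\[
\E\,\sigma^{2s}\le\big(6n^{-1/2}(ps)^{kp/2}\big)^s\le\big(s^{kp}n^{-1/3}\big)^s .
\]
\end{itemize}
Now replace the matrices by independent standard Gaussians in the order $A_1,B_2,A_2,B_3,\dots,B_k$. At each step, the directions being averaged appear in the law of no other remaining matrix. Indeed, $w_j'$ appears only in $B_j$ and $A_j$, and $\hat c_{ij}$ appears only in $A_i$ and $B_j$. So each step costs at most a factor $1+n^{-1/25}$, which proves \eqref{eq:side-G}.
\end{proof}

\subsection{The hierarchy is fooled}

\begin{proposition}\label{prop:fooled}
Let $d=\lfloor n^{c_0/3}\rfloor$. Then $\sos_d(K_W)\to k$ in probability.
\end{proposition}
\begin{proof}
Choose $U_W$ feasible for $\sos_d(K_W)$, with $u(W):=\E_GU_W\le\sos_d(K_W)+1/n$. By Lemma~\ref{lem:net} this choice can be made measurable in $W$. By \eqref{eq:trivial}, $\|u\|_2=O(1)$.

Let $v=v(G)$ be the vector of orthonormal Hermite polynomials of degree at most $d$. Its length is $r_0=e^{O(d\log n)}$. For $|y|=1$ and for $y=0$, take the PSD matrix $S(W,y)$ of least norm with
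\[
U_W(G)-\ip{G,x_W(y)}=v^\top S(W,y)\,v .
\]
Averaging over $G$ shows that $\tr S(W,y)=u(W)$. Since $x_W(0)=0$,
\begin{equation}\label{eq:difference}
\ip{G,x_W(y)}=v^\top\big(S(W,0)-S(W,y)\big)v .
\end{equation}

\paragraph{Smoothing in the design}
Let $\eps=1/\log n$ and $\eta=\exp(-d\log^2n)$. Let $D$ be the least degree allowed by Theorem~\ref{thm:smooth} for these parameters and size $r_0$. Then $D=d^{5/2}\log^{O(1)}n=o(D_0)$. Let $L=\Pi_{2D}\T_{1-\eps}$ act on functions of $W$.

For each $y$, let $S^+(\cdot,y)$ be the PSD-valued polynomial of degree at most $2D$ that is nearest to $LS(\cdot,y)$ in $L^2$. Put $E(\cdot,y)=LS(\cdot,y)-S^+(\cdot,y)$. These are measurable in $y$. Theorem~\ref{thm:smooth} gives
\[
\|E(\cdot,y)\|_2\le\eta\|u\|_2=O(\eta)\qquad\text{for every }y .
\]
Apply $L$ to \eqref{eq:difference} and discard the term $-v^\top S^+(W,y)v\le0$. For all $W$, $y$ and $G$,
\begin{equation}\label{eq:key}
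\ip{G,Lx_W(y)}\le v^\top S^+(W,0)\,v+|v|^2\big(|E(W,0)|+|E(W,y)|\big).
\end{equation}

\paragraph{Integrating against the planted law}
Fix $q<1$ and apply $\E_*$ to \eqref{eq:key}. The first term on the right is nonnegative and does not involve $y$. By \eqref{eq:side-G}, its integral is at most
\[
(1+o(1))\,\E\tr S^+(W,0)\le(1+o(1))\big(\E\,u+O(\eta\sqrt{r_0})\big)=\E\,u+o(1).
\]
For the second term, \eqref{eq:side-G} and Fact~\ref{fact:hyper} give $\E_*|v|^4\le2r_0^2\,9^d$. By \eqref{eq:side-y}, both $\E_*|E(W,0)|^2$ and $\E_*|E(W,y)|^2$ are $O(\eta^2)$. By Cauchy--Schwarz, this term contributes $o(1)$.

On the left, each $y_j$ is a polynomial in $W$ of constant degree with $\|y_j\|_2=O(1)$. So $\|y_j-Ly_j\|_2=O(\eps)$. Using both \eqref{eq:side-y} and \eqref{eq:side-G},
\[
\E_*\big|\ip{G,x_W(y)-Lx_W(y)}\big|\le\sum_j\big(\E_*|g_j|^2\big)^{1/2}\big(\E_*|y_j-Ly_j|^2\big)^{1/2}=O(\eps).
\]
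Altogether, $qk-o(1)\le\E\,u+o(1)$. As $q<1$ is arbitrary, $\liminf\E\,\sos_d(K_W)\ge k$. By \eqref{eq:trivial}, also $\E(\sos_d(K_W)-k)_+\to0$. These two facts give convergence in $L^1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
The bound on $\ld_{d_0}$ is Proposition~\ref{prop:cert}. Let $r\le\exp(n^{c_0/8})$ and $\eps=1/\log n$. The level required by Theorem~\ref{thm:opt} is at most $n^{5c_0/16}\log^{O(1)}n$, which is less than $\lfloor n^{c_0/3}\rfloor$ for large $n$. By Proposition~\ref{prop:fooled}, with probability $1-o(1)$,
\[
\sdp_r(K_W)\ge\frac{\sos_d(K_W)}{1+\eps}=k-o(1).
\]
Since $N=n^{O(1)}$, this covers all $r\le\exp(N^c)$ for some $c>0$.
\end{proof}

\section{Discussion}\label{sec:disc}

\subsection{Open problems}

\subsubsection{How large can the separation be?}
The dimensions of our layers grow very quickly with $k$, so the ratio we obtain grows very slowly with $N$. A weaker equivalence between the two models may still hold.

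\begin{openquestion}
Is $\sos_{d'}(K)\le\operatorname{polylog}(N)\cdot\ld_d(K)$ for every $K\subset\R^N$, with $d'=\operatorname{poly}(d,\log N)$?
\end{openquestion}

\subsubsection{Is there an explicit separation?}
The polynomial in Proposition~\ref{prop:cert} is sound when the design satisfies (W1) and (W2). A random design does, but we do not know how to check this efficiently. An explicit design would give a uniform polynomial-time algorithm that beats every small relaxation.

\subsubsection{What is the right level?}
The exponent $5/2$ in Theorem~\ref{thm:opt} comes from dividing the noise among logarithmically many rounds and then approximating in $L^4$. We do not know whether level $O_\eps(\log(rN))$ suffices.

\end{document}
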